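\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sd}{\operatorname{sd}}
\newcommand{\sym}{\mathbin{\triangle}}

\begin{document}

\title[Fluctuations of Round Droplets]{Equilibria and Their Fluctuations for a Droplet Model on a Random Substrate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The quasi-static droplet model is studied on a substrate with random defects of size $\eps$ and strength $\sigma=\eps^\alpha$, $1/3<\alpha<1/2$. The deviation of the least energy equilibrium from a circle, divided by $(\sigma\eps)^{2/3}$, is shown to converge in law. The limit is non-Gaussian, has roughness exponent $1/3$, and is the same for Gaussian and Poissonian defects of any smooth profile.
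\end{abstract}

\maketitle

\section{Introduction}
Let a small, very viscous droplet rest on a flat substrate and let $u$ be its height above the wetted region $\Omega(t)\subset\R^2$. In Greenspan's quasi-static approximation \cite{Gr} it moves according to
\begin{equation}\label{deq}\begin{cases}
 -\Delta u=\lambda&\text{ in }\Omega(t)\, ,\\
 u=0&\text{ on }\partial\Omega(t)\, ,\\
 \int_{\Omega(t)}u\, dx=V_0\, ,\\
 V=F\bigl(|\nabla u|/\sqrt{Q}\bigr)&\text{ on }\partial\Omega(t)\, .
\end{cases}\end{equation}
Here $V$ is the normal velocity of the contact line, $F$ is increasing with $F(1)=0$, and $\sqrt{Q(x)}$ is the equilibrium slope at the point $x$ of the substrate. The energy
\begin{equation}\label{energy}
 J(u)=\int|\nabla u|^2\, dx+\int_{\{u>0\}}Q\, dx
\end{equation}
decreases along the evolution. Its minimizers with volume $V_0$, the ground states, are the most stable equilibria. For $Q\equiv1$ all smooth equilibria are round, and Guidotti \cite{Gu} proved their stability. Real substrates carry defects, which make the contact line rough, and one would like to know what takes the place of the circle.

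This question is answered here for weak disorder. Take $V_0=\pi/4$, which makes the unperturbed radius equal to one, and
$$
 Q(x)=1+\mu(|x|^2-1)+\xi(x)\, .
$$
The random field $\xi$ has correlation length $\eps$ and amplitude $\sigma=\eps^\alpha$ with $1/3<\alpha<1/2$. The fixed number $\mu>0$ can be arbitrarily small and serves to locate the droplet. A random function $h_*$ on the circle will be constructed such that, in the sense of area and with probability tending to one, the contact line of every ground state is
\begin{equation}\label{main}
 r=1+(\sigma\eps)^{2/3}\bigl(h_*(\theta)+o(1)\bigr)\text{ as }\eps\to0\, .
\end{equation}
The law of $h_*$ depends on $\mu$ alone. It is not Gaussian, and $\E|h_*(\theta)-h_*(0)|^2$ is comparable to $|\theta|^{2/3}$ for small $\theta$. The precise statements are Theorems \ref{limit} and \ref{conv}. Disorder of fixed strength is not covered.

The exponent in \eqref{main} is a classical prediction of wetting physics \cite{JG,dG,RJ,HM}. Displacing a length $l$ of contact line by $a$ costs an energy $a^2$ and can gain $\sigma\eps\sqrt{al}$ from the defects, which suggests $a\sim(\sigma\eps)^{2/3}l^{1/3}$. The reasoning applies above the Larkin length $\eps/\sigma^2$, and $\alpha<1/2$ says that the droplet is much larger than this length. Rigorous work on \eqref{deq} with $Q\equiv1$ includes the convergence results \cite{FK14,Fe18}. On inhomogeneous substrates, minimizing drops are known to homogenize \cite{CM,MN}, and error bounds are available in periodic media \cite{FK18,Fe22}. These results do not describe the fluctuations. Closest to the present problem are the papers of Dembin, Elboim and Peled \cite{DEP}, which builds on \cite{DEHP}, and of Otto, Palmieri and Wagner \cite{OPW}, see also \cite{OP,COP}. For graphs with Dirichlet energy in a Brownian potential they determine exponents, tails, and the leading order of the energy. No limit law appears to have been obtained for the free boundary problem \eqref{energy}.

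The main obstacle is that the energy gained from defects at small scales is far larger than the energy differences which select the visible shape. The formal limit problem therefore has no finite minimum. After the notation is fixed in the next section, ground states are located in Section 3. In Section 4 the free boundary problem is reduced to the linearized operator of \cite{Gu} plus a random potential, without assuming that the contact line is a graph. Section 5 eliminates the shortest wavelengths and makes the potential Gaussian. In Section 6 a log-concavity argument shows that the divergent part of the energy is deterministic up to summable errors, and this produces $h_*$. The last section assembles the proof.

\section{Setup}
Let $B$ and $D$ be the discs of radius $1$ and $2$ about the origin, let $V_0=\pi/4$, and let $u_e=\frac12(1-|x|^2)_+$ be the round droplet. Fix $\mu\in(0,1)$, $\alpha\in(1/3,1/2)$, and a defect profile $q\in C^\infty_c(\R^2)$ with $\int q=1$. No sign or symmetry is required of $q$. Fix also a finite linear combination $M$ of independent Gaussian white noises and compensated Poisson processes of constant intensity on $\R^2$, normalized by $\E M(S)^2=|S|$. Constants $c,C>0$ depend only on these data. Set
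$$
 \sigma=\eps^\alpha\, ,\quad \xi(x)=\sigma\,(q*M)(x/\eps)\, ,\quad Q=1+\mu(|x|^2-1)+\xi\, .
$$
A \emph{ground state} is a minimizer of $J$ among the nonnegative $u\in H^1_0(D)$ with $\int u=V_0$. Its wetted region is $\Omega=\{u>0\}$. Ground states exist by the direct method whenever $Q>0$ on $D$.

Time plays no further role, and the following scales are used throughout:
\begin{equation}\label{scales}
 \gamma=(\sigma\eps)^{2/3}\, ,\quad \delta=\sigma\sqrt\eps\, ,\quad \kappa=\sigma^{1/3}\, ,\quad
 t_\eps=\frac\eps\gamma=\frac{\gamma^2}{\delta^2}=\eps^{(1-2\alpha)/3}\, .
\end{equation}
The notation $X\prec Y$, or $X=O_\prec(Y)$, means that for each $a>0$ the bound $|X|\le\eps^{-a}Y$ holds on an event whose probability tends to one as $\eps\to0$. The event does not depend on the parameters involved, such as points, arcs, functions, or the choice of ground state. Logarithmic factors are absorbed by this notation.

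Points are written as $x=re_\theta$ with $\theta\in\T=\R/2\pi\mathbb Z$. The coordinate $y=(r^2-1)/2$ is convenient since $dx=d\theta\, dy$. For $f:\T\to[-1/2,\infty)$ set
$$
 \Omega_f=\{y<f(\theta)\}\, ,\qquad U(f)=\int(1_{\Omega_f}-1_B)\,\xi\, dx=\int_\T\int_0^{f(\theta)}\xi(\theta,y)\, dy\, d\theta\, .
$$
Then $|\Omega_f\sym\Omega_g|=\|f-g\|_1$. Let $\Lambda$ be the Fourier multiplier on $\T$ with symbol $|k|$ for $k\ne0$ and $4$ for $k=0$. With the scalar product of $L^2(\T,d\theta)$, put
$$
 A=\Lambda-1+\mu\, ,\quad \|f\|^2=\langle f,\Lambda f\rangle\, ,\quad A[f]=\langle f,Af\rangle\, ,\quad H(f)=A[f]+U(f)\, .
$$
Notice that $\mu\|f\|^2\le A[f]\le\|f\|^2$. On nonconstant modes, $\Lambda-1$ is the Dirichlet-to-Neumann operator minus the identity, as in the linearization of \cite{Gu}.

Let $\cT_n$ be the space of real trigonometric polynomials of degree at most $n\ge2$ and $\Pi_n$ the orthogonal projection onto it. For $r=2\pi2^{-j}$, let $f_r$ be the step function obtained by averaging $f$ over the dyadic arcs of length $r$. As $\|\cdot\|$ is an $H^{1/2}$ norm,
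\begin{equation}\label{basic}
 \|f-f_r\|_2\le C\sqrt r\,\|f\|\, ,\quad \|f-\Pi_nf\|_2\le \frac{\|f\|}{\sqrt n}\, ,\quad \|\Pi_nf\|_\infty\le C\sqrt{\log n}\,\|f\|\, .
\end{equation}
Finally set $N=\lceil\eps^{-10}\rceil$ and $\cV=\{f\in\cT_N:\|f\|\le\eps^{2/3}\}$. For small $\eps$ the elements of $\cV$ satisfy $\|f\|_\infty\le\sqrt\eps$. Since $\delta\le\eps^{5/6}$, a bound $\|f\|\prec\delta$ places $f\in\cT_N$ in the interior of $\cV$.

\begin{lem}\label{noise}
One has $|\nabla^j\xi|\prec\sigma\eps^{-j}$ on $D$ for each $j\ge0$. For arcs $I\subset\T$, $|y|\le1/4$ and $j=0,1$,
\begin{equation}\label{arcs}
 \int_I\partial_y^j\xi(\theta,y)\, d\theta\prec\eps^{-j}\delta\,|I|^{1/2}\, .
\end{equation}
Moreover $U(f)\prec\delta\|f\|$ for all $f$ with $\|f\|_\infty\le1/4$.
\end{lem}
\begin{proof}
With $M_\eps(S)=\eps M(S/\eps)$ and $q_\eps=\eps^{-2}q(\cdot/\eps)$ one has $\xi=\sigma\eps\, q_\eps*M_\eps$. The cumulant of order $j\ge2$ of $\int k\, dM_\eps$ is bounded by $C^j\eps^{j-2}\int|k|^j$, so that
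\begin{equation}\label{moments}
 \Bigl\|\int k\, dM_\eps\Bigr\|_{L^p(\PP)}\le C_p\bigl(\|k\|_2+\eps\|k\|_\infty\bigr)\, ,\quad p<\infty\, .
\end{equation}
The first claim follows from Sobolev's embedding on squares of side $\eps$, Markov's inequality with large $p$, and a union bound. It implies \eqref{arcs} for $|I|\le\eps$. For longer arcs, the left side of \eqref{arcs} is $\int k\, dM_\eps$ with $|k|\le C\sigma\eps^{-j}$ and $k$ supported in a set of area $C\eps|I|$. Hence \eqref{moments} gives \eqref{arcs} when $y$ and the endpoints of $I$ lie on a grid of mesh $\eps^{10}$. The first claim extends it to all values.

For the last claim, pass from $0$ to $f$ through $f_{2\pi},f_\pi,\dots$, stopping at $r\asymp\eps$. By \eqref{arcs} and \eqref{basic}, $U(f_{2\pi})\prec\delta\|f\|$ and
$$
 U(f_r)-U(f_{2r})\prec\delta r^{-1/2}\|f_r-f_{2r}\|_1\le C\delta\|f\|\, .
$$
At the final scale, $U(f)-U(f_r)\prec\sigma\|f-f_r\|_1\le C\delta\|f\|$. There are $O(|\log\eps|)$ steps.
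\end{proof}

\section{Equilibria}
This section is deterministic. Put $\bar\sigma=\sigma+\|\xi\|_{L^\infty(D)}$, which is $O_\prec(\sigma)$, and assume that it is small. In particular $c\le Q\le C$. For an admissible $u$ set
$$
 X=\nabla u+x\, ,\quad \cE=\int_\Omega|X|^2\, dx\, ,\quad \beta=\int(1_\Omega-1_B)(|x|^2-1)\, dx\ge c\,|\Omega\sym B|^2\, .
$$
Since $\int x\cdot\nabla u=-2V_0$, expanding the square gives
\begin{equation}\label{split}
 J(u)-J(u_e)=\cE-(1-\mu)\beta+\int(1_\Omega-1_B)\,\xi\, dx\, .
\end{equation}
If $|\Omega|=\pi R^2$, Schwarz symmetrization yields $\int|\nabla u|^2+|\Omega|\ge\pi/(2R^4)+\pi R^2\ge3\pi/2$, and the last number is the value at $u_e$. By \eqref{split} with $\mu=0$ and $\xi=0$, this says that $\beta\le\cE$. A ground state therefore satisfies
\begin{equation}\label{coerc}
 \mu\,\cE\le\Bigl|\int(1_\Omega-1_B)\,\xi\, dx\Bigr|\le C\bar\sigma\sqrt\cE\, .
\end{equation}
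As $\nabla(u-u_e)=1_\Omega X-(1_\Omega-1_B)x$, Sobolev's inequality now shows that
\begin{equation}\label{crude}
 \cE\le C\bar\sigma^2\, ,\quad |\Omega\sym B|\le C\bar\sigma\, ,\quad \|u-u_e\|_{L^4}\le C\sqrt{\bar\sigma}\, .
\end{equation}
The \emph{shape function} of $u$ is
$$
 \rho(\theta)=\int_0^21_\Omega(re_\theta)\, r\, dr-\frac12\, .
$$
The comparison arguments in the next proof are those of Alt and Caffarelli \cite{AC}, adapted to the volume constraint.

\begin{prop}\label{loc}
Let $u$ be a ground state and $d=\bar\sigma^{1/3}$.\\
{\bf (a)} The total variation of $\rho$ is at most $C$.\\
{\bf (b)} Up to null sets, $B_{1-Cd}\subset\Omega\subset B_{1+Cd}$, and $w:=|x|^2+2u\ge1/4$ on $D$.\\
{\bf (c)} $|\Omega\sym\Omega_\rho|\le C\cE$.
\end{prop}
\begin{proof}
Among the functions $v\in H^1_0(D)$ of integral $V_0$ which vanish a.e.\ outside $\Omega$, $u$ has the least Dirichlet integral, as comparison with a multiple of $|v|$ shows. Thus
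\begin{equation}\label{el}
 \int\nabla u\cdot\nabla\phi=\lambda\int\phi\quad\text{if $\phi\in H^1_0(D)$ vanishes a.e.\ outside }\Omega\, ,
\end{equation}
where $\lambda=\|\nabla u\|_2^2/V_0\le C$. Testing with $\phi\min(u/\tau,1)$ for smooth $\phi\ge0$ and letting $\tau\to0$ gives $-\Delta u\le\lambda$ in $\R^2$.

Suppose $0\le\phi\le u$ and $\int\phi=aV_0$ with $a\le1/2$. By \eqref{el}, the Dirichlet integral of $(u-\phi)/(1-a)$ exceeds that of $u$ by $(1-a)^{-2}\|\nabla(\phi-au)\|_2^2\le4\|\nabla\phi\|^2_2$. Minimality implies
\begin{equation}\label{cap}
 |\Omega\cap\{\phi=u\}|\le C\|\nabla\phi\|_2^2\, .
\end{equation}

(a) For $\phi=\min(u,\tau)$ with small $\tau$, \eqref{el} and \eqref{cap} give $\|\nabla\phi\|_2^2\le C\tau$ and $|\{0<u\le\tau\}|\le C\tau$. Hence $\|\nabla\phi/\tau\|_1\le C$. Letting $\tau\to0$ bounds the perimeter of $\Omega$, and with it the variation of $\rho$.

(b) Let $r=Kd$ with a constant $K\ge1$. By \eqref{crude}, the mean of $|u-u_e|$ on any disc of radius $r$ is at most $CK^{-3/2}r$. Let $|z|\ge1+3r$ and let $b>0$ be a small constant. For large $K$ and small $\bar\sigma$, the inequality $-\Delta u\le\lambda$ then gives $u\le br/4$ on $B_{2r}(z)$. Put
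$$
 \psi=br\bigl(1-r/|x-z|\bigr)_+\, ,\qquad \phi=(u-\psi)_+1_{B_{2r}(z)}\, .
$$
The function $\phi$ has compact support in $B_{2r}(z)$ and equals $u$ on $B_r(z)$. In the annulus between these discs, $\Delta\psi\le-b/(8r)\le-\lambda$. By \eqref{el} and the trace inequality $\int_{\partial B_r}u\le\int_{B_r}(2u/r+|\nabla u|)$,
$$
 \|\nabla\phi\|_2^2\le\lambda\int_{B_r(z)}u+b\int_{\partial B_r(z)}u\le Cb\bigl(|\Omega\cap B_r(z)|+\|\nabla\phi\|_2^2\bigr)\, .
$$
For small $b$ this and \eqref{cap} force $\phi=0$, which proves the outer inclusion.

Now let $|z|\le1-Kd$ with $K$ large. The mean of $u$ on $B_d(z)$ is at least $Kd/4$, and so is its mean on the boundary of some concentric disc $B'$ of radius at most $d$. By Harnack's inequality, the harmonic replacement $v$ of $u$ in $B'$ satisfies $v\ge\frac K8\operatorname{dist}(\cdot,\partial B')$. Hardy's inequality and comparison of $u$ with the admissible multiple of $\max(u,v)$ give
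$$
 cK^2|B'\setminus\Omega|\le\int_{B'}|\nabla(v-u)_+|^2\le C|B'\setminus\Omega|\, .
$$
So $|B'\setminus\Omega|=0$, which proves the inner inclusion. In the inner disc $-\Delta u=\lambda$, and $u$ is smooth and positive there. For $|z|\le1/2$, superharmonicity gives $u(z)\ge u_e(z)-Cd$. Hence $w\ge1/4$ everywhere.

(c) On almost every ray, $u$ is absolutely continuous and has a first zero $R\ge1/2$. Let $S$ be the wetted part of the ray beyond $R$. Since $\int_S\partial_ru\, dr=0$,
$$
 |S|/2\le\int_S(\partial_ru+r)\, dr\le|S|^{1/2}\Bigl(\int_S|X|^2dr\Bigr)^{1/2}.
$$
On this ray, each of $\Omega$ and $\Omega_\rho$ consists of $[0,R)$ and a set whose measure with respect to $r\,dr$ is $\int_Sr\, dr$. Integration in $\theta$ concludes the proof.
\end{proof}
By (b), ground states stay away from $\partial D$. They are thus equilibria of \eqref{deq} in the variational sense of \cite{AC}.

\section{Linearization}
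The set $\Omega$ is not known to be a graph, so the energy cannot be expanded in the usual way. Two exact identities replace the expansion. Extend $f\in\cT_N$ to $B$ by
$$
 \Phi=\hat f_0(2r^2-1)+\sum_{k\ne0}\hat f_kr^{|k|}e^{ik\theta}\, .
$$
Then $\int_B\Phi=0$ and $\int_B|\nabla\Phi|^2=\|f\|^2$. On $\cT_N$, conjugation has norm $O(\log N)$ in $L^\infty$. The maximum principle therefore gives
\begin{equation}\label{slope}
 b(f):=\|\nabla\Phi\|_\infty\le C\log N\,\|\Lambda f\|_\infty\, .
\end{equation}

\begin{lem}\label{dual}
If $u$ is a ground state, $f\in\cT_N$ and $b=b(f)\le1$, then
$$
 \cE\ge2\langle\rho,\Lambda f\rangle-\|f\|^2-C\bigl(b+\sqrt{\bar\sigma}\bigr)\bigl(\cE+\|f\|^2\bigr)\, .
$$
\end{lem}
\begin{proof}
Note that $\nabla w=2X$ on $\Omega$, while $w=|x|^2$ and $\nabla w=2x$ a.e.\ on $D\setminus\Omega$. Define $Y=w^{-1/2}\nabla\Phi(x/\sqrt w)$ on $\Omega$. It suffices to estimate the two terms in $\cE\ge2\int_\Omega X\cdot Y-\int_\Omega|Y|^2$.

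Along almost every ray, $\tau=r/\sqrt w$ is absolutely continuous, takes values in $[0,1]$, and goes from $0$ to $1$. One has $\tau\tau'=\frac rw(1-x\cdot X/w)$ on $\Omega$ and $\tau'=0$ a.e.\ elsewhere. The one-dimensional substitution rule, which requires no monotonicity, yields
$$
 \int_\Omega|Y|^2\Bigl(1-\frac{x\cdot X}w\Bigr)dx=\int_B|\nabla\Phi|^2dx=\|f\|^2\, .
$$
Since $|Y|\le2b$, it follows that $\|Y\|_2^2\le\|f\|^2+Cb\|Y\|_2\sqrt\cE$. Hence $\|Y\|_2^2\le\|f\|^2+Cb(\cE+\|f\|^2)$.

Next let $k\ne0$, $P=r^{|k|}e^{ik\theta}$, and $\Psi'(w)=\frac12w^{-|k|/2}$. As $P$ is harmonic and $w$ is constant on $\partial D$, the integral of $\nabla\Psi(w)\cdot\nabla P$ over $D$ vanishes. Outside $\Omega$ the integrand is $|k|e^{ik\theta}$. Therefore
$$
 \int_\Omega w^{-|k|/2}X\cdot\nabla P\, dx=|k|\int_\Omega e^{ik\theta}dx=|k|\int_\T\rho\, e^{ik\theta}d\theta\, .
$$
Thus each nonconstant mode of $f$ contributes equally to $\int_\Omega X\cdot Y$ and to $\langle\rho,\Lambda f\rangle$. The constant mode contributes $4\hat f_0\int_\Omega X\cdot x/w$ and $4\hat f_0\int_\T\rho$, respectively. Now
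$$
 \int_\Omega X\cdot x\, dx=\int(1_\Omega-1_B)|x|^2dx=\int_\T\rho\, d\theta+\beta\, ,
$$
and $\|w-1\|_{L^2(\Omega)}\le C\sqrt{\bar\sigma}$ by \eqref{crude}. The two contributions differ by at most $C\sqrt{\bar\sigma}\,\|f\|\sqrt\cE$.
\end{proof}

\begin{thm}\label{lin}
For every ground state there is an $f\in\cV$ such that
$$
 \|f\|\prec\delta\, ,\qquad|\Omega\sym\Omega_f|\prec\delta^2/\kappa\, ,\qquad H(f)-\min_\cV H\prec\kappa\delta^2\, .
$$
\end{thm}
\begin{proof}
Set $a=d\,|\log\eps|$, so that $\kappa\le a\prec\kappa$. Let $f$ minimize the convex function $\|f\|^2+a\|\rho-f\|_1$ over $\cT_N$. There is then a function $\phi$ with
$$
 |\phi|\le1\, ,\quad\langle\phi,\rho-f\rangle=\|\rho-f\|_1\, ,\quad2\Lambda f=a\,\Pi_N\phi\, .
$$
Since $\|\Pi_N\phi\|_\infty\le C\log N$, \eqref{slope} gives $b(f)\prec\kappa$. Proposition \ref{loc}(a) gives $\|\rho-\Pi_N\rho\|_1\le CN^{-1/2}$, whence $2\langle\rho-f,\Lambda f\rangle\ge a\|\rho-f\|_1-\eps^5$. Lemma \ref{dual} now implies
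\begin{equation}\label{huber}
 \|f\|^2+a\|\rho-f\|_1\le\bigl(1+O_\prec(\kappa)\bigr)\cE+2\eps^5\, .
\end{equation}
In particular $\|f\|\le C\bar\sigma$ and $\|f\|_\infty\le d$. By Proposition \ref{loc}, the set $\Omega\sym\Omega_f$ lies in $\{|y|\le Cd\}$ and has area $S\le\|\rho-f\|_1+C\cE$. Consequently
\begin{equation}\label{replace}
 \beta=\|f\|_2^2+O(dS)\, ,\qquad\int(1_\Omega-1_B)\,\xi\, dx=U(f)+O(dS)\, .
\end{equation}
By \eqref{huber}, $dS\le o(1)(\cE+\eps^5)$. Thus \eqref{coerc} and Lemma \ref{noise} give
$$
 \mu\,\cE\le O_\prec(\delta)(\cE+\eps^5)^{1/2}+o(1)(\cE+\eps^5)\, ,
$$
so that $\cE\prec\delta^2$. The first two claims follow from \eqref{huber}. Inserting \eqref{huber} and \eqref{replace} into \eqref{split}, and using $a\ge Cd$, one also finds
\begin{equation}\label{lower}
 J(u)-J(u_e)\ge H(f)-O_\prec(\kappa\delta^2)\, .
\end{equation}

For a matching competitor, let $g$ minimize $H$ on $\cV$ and let $\Phi$ be its extension. From $H(g)\le0$ and Lemma \ref{noise} it follows that $\|g\|\prec\delta$. So $g$ is an interior point, $2Ag=-\Pi_N\xi(\cdot,g)$, and $b=b(g)\prec\sigma$. The map $\Theta(x)=x\sqrt{1+2\Phi(x)}$ is within $Cb$ of the identity in $C^1$ and takes $B$ onto $\Omega_g$. Define $v$ by $v\circ\Theta=(1+2\Phi)u_e$. It is positive in $\Omega_g$, vanishes on its boundary, and satisfies $v+y=\Phi\circ\Theta^{-1}$. Hence
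$$
 \int_{\Omega_g}|\nabla v+x|^2\le(1+Cb)\|g\|^2
$$
and, as $\int_B\Phi=0$,
$$
 \int v-V_0=\int_B\Phi\,(\det D\Theta-1)-\tfrac12\|g\|_2^2=O(\|g\|^2)\, .
$$
Multiplying $v$ by a factor $1+O(\|g\|^2)$ restores the volume. It preserves the first bound because $\|g\|\le Cb$. By minimality and \eqref{split}, $J(u)-J(u_e)\le H(g)+O_\prec(\sigma\delta^2)$. Together with \eqref{lower} this is the last claim.
\end{proof}

\section{Averaging}
Fix a power of two $n$ and a dyadic arc length $\ell$ such that
\begin{equation}\label{meso}
 n\asymp\kappa^2/\eps\, ,\qquad\ell\asymp\eps/\kappa^4\, .
\end{equation}
Write $f\in\cV$ as $f=m+g$ with $m=\Pi_nf$, and set $\zeta_m(\theta)=\xi(\theta,m_\ell(\theta))$. The first two lemmas show that optimizing over $g$ lowers the energy by an amount which is almost independent of $m$.

\begin{lem}\label{taylor}
For $f=m+g\in\cV$,
$$
 H(f)=H(m)+A[g]+\langle\zeta_m,g\rangle+O_\prec\bigl(\kappa\|f\|^2\bigr)\, .
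$$
\end{lem}
\begin{proof}
Let $R(\phi)=U(\phi)-U(m_\ell)-\langle\zeta_m,\phi-m_\ell\rangle$. The error is $R(f)-R(m)$, so it is enough to bound $R(\phi)$ for $\phi=f,m$. Consider the chain $m_\ell,\phi_\ell,\phi_{\ell/2},\dots$, stopped at a scale comparable to $\eps$. By \eqref{basic} and $1/n\le\ell$, all its members and $\phi$ itself are within $C\sqrt\ell\,\|f\|$ of $m_\ell$ in $L^2$. Two consecutive members $\phi',\phi''$ are constant on arcs of some length $r$ and satisfy $\|\phi'-\phi''\|_2\le C\sqrt r\,\|f\|$. Apply \eqref{arcs} with $j=1$ on each arc and sum with the Cauchy--Schwarz inequality. This gives
\begin{align*}
 R(\phi'')-R(\phi')&\prec\frac{\delta}{\eps\sqrt r}\,\|\phi''-\phi'\|_2\bigl(\|\phi'-m_\ell\|_2+\|\phi''-m_\ell\|_2\bigr)\\
 &\le C\frac{\delta\sqrt\ell}\eps\|f\|^2\le C\kappa\|f\|^2\, .
\end{align*}
The step from the last member to $\phi$ obeys the same bound because $\partial_y\xi\prec\sigma/\eps$.
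\end{proof}

Let $\cK=A^{-1}(\Pi_N-\Pi_n)$. On the range of $\Pi_N-\Pi_n$, the minimum of $A[g]+\langle\zeta_m,g\rangle$ is $-\frac14\langle\zeta_m,\cK\zeta_m\rangle$. It is attained at $g=-\frac12\cK\zeta_m$.

\begin{lem}\label{const}
There is a deterministic number $e_\eps\prec\delta^2$ such that $\langle\zeta_m,\cK\zeta_m\rangle=e_\eps+O_\prec(\kappa\delta^2)$ for all $m\in\cV\cap\cT_n$.
\end{lem}
\begin{proof}
The convolution kernel of $\cK$ satisfies $\|\cK\|_2^2\le C/n$ and $|\cK|\le C\log N$. Summation by parts also gives $|\cK(\theta)|\le C/(n|\theta|)$. For dyadic arcs $I,I'$ of length $\ell$, let $k_{II'}$ be the norm of $\cK(\theta-\theta')$ in $L^2(I\times I')$. It is at most $C\sqrt{\ell/n}$ in general, and at most $C/(nj)$ for arcs at distance $j\ell>0$. Thus $\sum_{I,I'}k_{II'}\prec(n\ell)^{-1/2}\asymp\kappa$.

The quantity to be estimated is a sum over $I,I'$ of terms
$$
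 S_{II'}(y,y')=\bigl\langle1_I\,\xi(\cdot,y),\cK\,1_{I'}\,\xi(\cdot,y')\bigr\rangle\, ,\quad|y|,|y'|\le\sqrt\eps\, ,
$$
with $y=y'$ if $I=I'$. Fix $y,y'$ and divide the plane into sectors of angle comparable to $\eps$. Splitting $M_\eps$ accordingly gives $S_{II'}=\sum_{i,j}\langle X_i,\cK X'_j\rangle$, where the pairs $(X_i,X_i')$ are independent and centered. The functions $X_i$ are supported in subsets of $I$ of length $O(\eps)$ with bounded overlap, and likewise the $X_j'$ in $I'$. By \eqref{moments}, their $L^2$ norms are $O(\delta)$ in every $L^p(\PP)$.

Burkholder's inequality $\|\sum Z_i\|_p^2\le C_p\sum\|Z_i\|_p^2$ holds for martingale differences and $p\ge2$. Use it once for the terms with $i=j$, and twice for those with $i<j$ and with $i>j$. The result is
$$
 \|S_{II'}-\E S_{II'}\|_{L^p(\PP)}\le C_p\,\delta^2k_{II'}\, .
$$
As in Lemma \ref{noise}, a grid in $(y,y')$ makes $S_{II'}-\E S_{II'}\prec\delta^2k_{II'}$ uniform in all parameters. These errors sum to $O_\prec(\kappa\delta^2)$.

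It remains to compare the means. The covariance of $\xi$ has the form $\sigma^2\mathcal C((x-x')/\eps)$ with $\mathcal C\in C_c^\infty$. Hence $\E S_{II}(y,y)$ differs from $\E S_{II}(0,0)$ by at most $C\sigma^2\eps\ell|y|\log N$. For $I\ne I'$ the mean vanishes unless the arcs are adjacent, and then it is at most $C\sigma^2\eps^2\log N$. With $e_\eps=\sum_I\E S_{II}(0,0)=O(\delta^2\log N)$, the total discrepancy is $O_\prec\bigl(\delta^2(\sqrt\eps+\eps/\ell)\bigr)$, which is $O_\prec(\kappa\delta^2)$.
\end{proof}

The potential acting on the long waves will now be replaced by a Gaussian one. Let $\varphi(\theta,y)=\int q(ye_\theta+se_\theta^\perp)\, ds$ and $\varphi_t(\theta,y)=t^{-1}\varphi(\theta,y/t)$, so that $\int\varphi_t\, dy=1$. For $t>0$ and a function $h$ on $\T$ put
$$
 k_t(h)(\theta,y)=\int_0^{h(\theta)}\varphi_t(\theta,z-y)\, dz\, ,\qquad k_0(h)=1_{\{y<h(\theta)\}}-1_{\{y<0\}}\, .
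$$
Given a white noise $\dot W$ on $\T\times\R$, define $W_t(h)=\int k_t(h)\, d\dot W$ for $t\ge0$. Then
\begin{equation}\label{incr}
 \E|W_0(h)-W_0(h')|^2=\|h-h'\|_1\, ,\qquad\E|W_t(h)-W_t(h')|^2\le C\|h-h'\|_1\, .
\end{equation}
On each $\cT_n$ these fields have continuous versions, which are smooth if $t>0$. Notice that $W_0$ does not involve $q$.

\begin{lem}\label{couple}
The substrate and $\dot W$ can be coupled so that, for $m\in\cV\cap\cT_n$,
$$
 U(m)=\gamma^2W_{t_\eps}(m/\gamma)+O_\prec\bigl(\kappa\delta\|m\|\bigr)\, .
$$
\end{lem}
\begin{proof}
Tusn\'ady's theorem \cite{Tu,CL} couples $L$ independent uniform points in the unit square with a pinned Brownian sheet $B_L$ in the following way. With probability at least $1-C/L$, the number of points in every coordinate rectangle $S$ is within $C\log^2L$ of $L|S|+\sqrt L\,B_L(S)$. Let now $L$ be Poisson with large mean $\bar L$, and couple it by quantiles with a standard normal $Z$. Then $L-\bar L-\sqrt{\bar L}\,Z$ and $\sqrt L-\sqrt{\bar L}$ are bounded in probability. The conditional law of $B_L$ does not depend on $(L,Z)$, so $B_L(S)+Z|S|$ is a white noise.

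Apply this to each Poisson component of $M_\eps$ in the area preserving coordinates $(\theta,y)$, $|y|\le1/4$. One obtains a white noise $\mathcal W$, extended independently to $\T\times\R$, such that
\begin{equation}\label{kmt}
 M_\eps(S)-\mathcal W(S)\prec\eps\quad\text{for all rectangles }S\subset[0,2\pi]\times[-\tfrac14,\tfrac14]\, .
\end{equation}

For $|y|\le\sqrt\eps$ let $\Xi(\theta,y)=\int_0^\theta\xi(\vartheta,y)\, d\vartheta$. This equals $\sigma\eps\int k\, dM_\eps$, where
$$
 k(\theta',y')=\int_0^\theta q_\eps\bigl(x(\vartheta,y)-x(\theta',y')\bigr)d\vartheta\, .
$$
Where it matters, the argument of $q_\eps$ is $(y-y')e_{\theta'}+(\vartheta-\theta')e^\perp_{\theta'}+O(\eps^{3/2})$. So $k$ differs from $\tilde k=1_{[0,\theta]}(\theta')\varphi_\eps(\theta',y-y')$ by $O(\eps^{-1/2})$ on a strip of area $O(\eps)$, and by $O(1/\eps)$ on two end regions of area $O(\eps^2)$. By \eqref{moments}, $\int(k-\tilde k)\, dM_\eps\prec1$ for $(\theta,y)$ on a grid of mesh $\eps^{10}$. Integration by parts in both variables and \eqref{kmt} give $\int\tilde k\, d(M_\eps-\mathcal W)\prec1$. Therefore
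\begin{equation}\label{strong}
 \Xi-\tilde\Xi\prec\sigma\eps\, ,\quad\text{where }\tilde\Xi=\sigma\eps\int\tilde k\, d\mathcal W\, .
\end{equation}
The bound extends from the grid to all $(\theta,y)$ by Lemma \ref{noise} and the Gaussian modulus of continuity of $\tilde\Xi$.

An integration by parts shows that
$$
 U(m)=\int_0^{m(0)}\Xi(2\pi,y)\, dy-\int_0^{2\pi}\Xi\bigl(\theta,m(\theta)\bigr)m'(\theta)\, d\theta\, .
$$
By Fubini's theorem, the same expression with $\tilde\Xi$ equals $\sigma\eps\int k_\eps(m)\, d\mathcal W$. Let $\dot W$ be the white noise obtained from $\mathcal W$ by rescaling $y$ with $\gamma$. The last integral then becomes $\sigma\eps\sqrt\gamma\,W_{t_\eps}(m/\gamma)=\gamma^2W_{t_\eps}(m/\gamma)$. The claim follows from \eqref{strong}, since $|m(0)|+\|m'\|_1\le C\sqrt n\,\|m\|$ and $\sigma\eps\sqrt n\asymp\kappa\delta$.
\end{proof}

\section{The Limit Curve}
In this section $n\ge2$ is any power of two and $t\in[0,1]$. The object of study is the minimizer $h_{n,t}$ of $A[h]+W_t(h)$ over $\cT_n$. For a deterministic function $s$, the sheared noise $\dot W(\theta,y+s(\theta))$ is again a white noise, and the potential it generates is $W_t(s+\cdot)-W_t(s)$. This statistical tilt symmetry is also the basis of \cite{DEHP,DEP}. Combined with convexity, it shows that a stationary Gaussian field fluctuates no more at the minimizer than at a fixed point, however large its mean may become.

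\begin{lem}\label{key}
Let $\mathsf a$ be a positive definite quadratic form on a Euclidean space $\cT$, and let $(W,Z):\cT\to\R\times\R^j$ be a continuous centered Gaussian field. Assume that $W(0)=0$ and $0<\E W(h)^2\le C|h|$ for $h\ne0$, that the law of $\bigl(W(h+\cdot)-W(h),Z(h)\bigr)$ is independent of $h$, and that $\operatorname{Cov}Z(0)\le v\operatorname{id}$. Then $\mathsf a+W$ almost surely has a unique minimizer $h^\circ$. Its law is symmetric, and $Z^\circ=Z(h^\circ)$ satisfies
\begin{equation}\label{poinc}
 \operatorname{Var}\phi(Z^\circ)\le v\,\E|\nabla\phi(Z^\circ)|^2\, ,\qquad\E\, e^{z\cdot(Z^\circ-\E Z^\circ)}\le e^{v|z|^2/2}
\end{equation}
for all polynomials $\phi$ and all $z\in\R^j$.
\end{lem}
\begin{proof}
By Dudley's bound and Gaussian concentration \cite{LT}, $\sup_h|W(h)|/(1+|h|)$ has all moments. So the minimum is attained and has all moments. A continuous Gaussian field whose increments are nondegenerate has almost surely at most one minimizer \cite[Lemma 2.6]{KP}. The law of $W$ is determined by the even function $\E W(h)^2$, which gives the symmetry.

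For $T>0$ and given the fields, sample $h_T$ with density proportional to $e^{-(\mathsf a+W)/T}$. By stationarity, for bounded $\phi$,
$$
 \E\,\phi\bigl(Z(h_T)\bigr)=\int_\cT\E\,\frac{\phi(Z(0))}{\mathcal Z(W,h)}\, dh\, ,\qquad
 \mathcal Z(W,h)=\int_\cT e^{-[\mathsf a(h+s)-\mathsf a(h)+W(s)]/T}ds\, .
$$
Because $\mathsf a$ is quadratic, the exponent is affine in the pair $(W,h)$. By H\"older's inequality, $1/\mathcal Z$ is jointly log-concave. Write $W=LZ(0)+W'$, with $L$ linear and $W'$ Gaussian and independent of $Z(0)$. The law of $Z(h_T)$ then has the density
$$
 z\mapsto\int_\cT\E\,\frac1{\mathcal Z(Lz+W',h)}\, dh
$$
with respect to the law of $Z(0)$. Integrating out variables against Lebesgue or Gaussian measure preserves log-concavity. This is Pr\'ekopa's theorem \cite{Pr}, see \cite{Bo} for infinite dimensions. So the density is log-concave.

By the Bakry--\'Emery criterion \cite{BGL}, any probability measure with a log-concave density relative to a Gaussian of covariance at most $v\operatorname{id}$ satisfies \eqref{poinc}. As $T\to0$, $h_T\to h^\circ$ in probability. The variance bound then keeps the means bounded, the exponential bound gives uniform integrability, and \eqref{poinc} passes to the limit.
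\end{proof}

Below, the lemma is applied to convex combinations of $W_0$, $W_t$ and $W_0(s+\cdot)-W_0(s)$. They are nondegenerate, since their kernels have $y$-integral $h(\theta)$. Stationarity always comes from the shear. Standard deviation is denoted by $\sd$, and an \emph{$\eta$-minimizer} is an $h\in\cT_n$ at which $A[\cdot]+W_t$ is within $\eta$ of its minimum.

\begin{prop}\label{gauss}
{\bf (a)} $\E\sup\|h-h_{n,t}\|_1\le C\sqrt{\eta\log n}$, where the supremum is over all $\eta$-minimizers $h$.\\
{\bf (b)} For $0\ne s\in\cT_n$ and $x>0$,
$$
 \PP\bigl(|\langle h_{n,0},As\rangle|>x\bigr)\le2\exp\Bigl(-\frac{x^3}{2A[s]\,\|s\|_1}\Bigr)\, .
$$
{\bf (c)} For $t>0$, $\E\|h_{n,t}\|^2\le Ct^{-1}\log n$ and $\E\|h_{n,t}-h_{n,0}\|_1\le Ct^{1/4}\sqrt{\log n}$.\\
{\bf (d)} $\E\|h_{2n,0}-h_{n,0}\|_1\le Cn^{-1/13}$.
\end{prop}
\begin{proof}
For $s\in\cT_n$ set $G(s)=G_{n,t}(s)=\min_{h\in\cT_n}\bigl(A[h-s]+W_t(h)\bigr)$. Then $G(s)-W_t(s)$ is the value of $G(0)$ for the sheared noise, so that $\E G(s)=\E G(0)$. Using an $\eta$-minimizer $h$ as a competitor for $G(\pm s)$ gives
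\begin{equation}\label{sandwich}
 G(-s)-G(0)-A[s]-\eta\le2\langle h,As\rangle\le G(0)-G(s)+A[s]+\eta\, .
\end{equation}
The interval in \eqref{sandwich} has expected length $2A[s]+2\eta$.

(a) Given $\theta$ and $a>0$, choose $s\in\cT_n$ such that $\langle h,As\rangle=a\,\Pi_nh(\theta)$ for all $h$. Then $A[s]\le Ca^2\log n$, and \eqref{sandwich} gives
$$
 \E\sup|h(\theta)-h_{n,t}(\theta)|\le Ca\log n+\eta/a\, .
$$
Optimize in $a$ and integrate over $\theta$.

The same argument compares two problems. Let $G'=G_{n',t'}$ with $n'\ge n$ and suppose that $\Gamma=G-G'$ satisfies $\sd\Gamma(s)\le\eta$ for all $s\in\cT_n$. The mean of $\Gamma(s)$ does not depend on $s$. The intervals \eqref{sandwich} for the two exact minimizers have endpoints which differ by $|\Gamma(\pm s)-\Gamma(0)|$. Hence $\E|\langle h_{n,t}-h_{n',t'},As\rangle|\le A[s]+2\eta$, and so
\begin{equation}\label{compare}
 \E\|h_{n,t}-\Pi_nh_{n',t'}\|_1\le C\sqrt{\eta\log n}\, .
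\end{equation}

(b) Let $Z(h)=W_0(h+s)-W_0(h)$, which has variance $\|s\|_1$, and let $h_\tau$ minimize $A[\cdot]+W_0+\tau Z$. The minimum is concave in $\tau$, with derivative $Z(h_\tau)$ almost everywhere. Thus
$$
 G_{n,0}(s)-G_{n,0}(0)=\int_0^1Z(h_\tau)\, d\tau\, .
$$
The left side is centered. By \eqref{poinc} and Jensen's inequality, its Laplace transform is at most $e^{z^2\|s\|_1/2}$. So \eqref{sandwich} gives
$$
 \PP\bigl(|\langle h_{n,0},As\rangle|>A[s]\bigr)\le2\exp\bigl(-A[s]^2/(2\|s\|_1)\bigr)\, .
$$
Now replace $s$ by $xs/A[s]$.

(c) Take for $Z$ the $L^2$-gradient of $W_t$ on $\cT_n$. Its covariance is at most $(C/t)\operatorname{id}$. At the minimizer $Z^\circ=-2Ah_{n,t}$, which is centered by symmetry. Applying \eqref{poinc} to each Fourier coefficient gives
$$
 4\,\E A[h_{n,t}]=\E\langle Z^\circ,A^{-1}Z^\circ\rangle\le Ct^{-1}\log n\, .
$$
Next let $\chi(\theta,y)=\int_{-\infty}^y\varphi_t(\theta,z)\, dz-1_{\{y>0\}}$, which is bounded and vanishes for $|y|>Ct$. Then $W_t(h)-W_0(h)=Z(h)-Z(0)$, where now $Z(h)=\int\chi(\theta,h(\theta)-y)\, d\dot W$ has variance at most $Ct$. Interpolate as in (b), and use \eqref{poinc} and Minkowski's inequality. This proves
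\begin{equation}\label{sd1}
 \sd\bigl(G_{n,t}(s)-G_{n,0}(s)\bigr)\le C\sqrt t
\end{equation}
for $s=0$. The shear extends it to all $s\in\cT_n$, because $\sd(W_t(s)-W_0(s))\le C\sqrt t$. The second bound follows from \eqref{compare}.

(d) Let $P=\Pi_{2n}-\Pi_n$ and $t>0$. For $\tau\in(0,1]$, let $h_\tau$ minimize
$$
 A[\Pi_nh]+\tau^{-1}A[Ph]+W_t(h)
$$
over $\cT_{2n}$. The minimum equals $G_{2n,t}(0)$ at $\tau=1$ and tends to $G_{n,t}(0)$ as $\tau\to0$. With $Z=P\nabla W_t$, the Euler--Lagrange equation gives $Z(h_\tau)=-2\tau^{-1}APh_\tau$. Hence $Z(h_\tau)$ is centered, and the derivative of the minimum is, for almost every $\tau$,
$$
 -\tau^{-2}A[Ph_\tau]=-\tfrac14\bigl\langle Z(h_\tau),A^{-1}Z(h_\tau)\bigr\rangle\, .
$$
The range of $P$ has dimension $2n$, and $A\ge n$ on it. Two applications of \eqref{poinc} show that the variance of this derivative is at most
$$
 \frac Ct\,\E\|A^{-1}Z(h_\tau)\|_2^2\le\frac Ct\cdot\frac1{n^2}\cdot\frac nt=\frac C{t^2n}\, .
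$$
Integrate in $\tau$, use the shear, and combine with \eqref{sd1} for $t=n^{-1/3}$. The outcome is
$$
 \sd\bigl(G_{2n,0}(s)-G_{n,0}(s)\bigr)\le C\Bigl(\sqrt t+\frac1{t\sqrt n}\Bigr)\le Cn^{-1/6}\, ,\quad s\in\cT_n\, .
$$
By \eqref{compare}, $\E\|h_{n,0}-\Pi_nh_{2n,0}\|_1\le Cn^{-1/12}\sqrt{\log n}$. Finally, $Ph(\theta)=\langle h,As\rangle$ for an $s\in\cT_{2n}$ with $A[s]\le C$ and $\|s\|_1\le C\|s\|_2\le Cn^{-1/2}$. So (b) yields $\E\|Ph_{2n,0}\|_1\le Cn^{-1/6}$.
\end{proof}

\begin{thm}\label{limit}
As $n\to\infty$ along powers of two, $h_{n,0}$ converges to a random function $h_*$, with $\E\|h_{n,0}-h_*\|_1\le Cn^{-1/13}$. The limit is determined by $\dot W$. Its law is rotation invariant and depends only on $\mu$. For $x>0$ and $0<|\theta|\le c$,
\begin{gather}
 \PP\bigl(|h_*(0)|>x\bigr)+\PP\bigl(|h_*(\theta)-h_*(0)|>x|\theta|^{1/3}\bigr)\le Ce^{-cx^3}\, ,\label{tail}\\
 c|\theta|^{2/3}\le\E|h_*(\theta)-h_*(0)|^2\le C|\theta|^{2/3}\, .\label{rough}
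\end{gather}
In particular $h_*$ is H\"older continuous of every order below $1/3$, and it is not Gaussian.
\end{thm}
\begin{proof}
Convergence follows from Proposition \ref{gauss}(d). The statements about the law are inherited from $A$ and $W_0$.

Part (b) of the same proposition passes to the limit. Let $h^j$ be the smooth Littlewood--Paley block of $h_*$ at frequency $2^j$. Both $h^j(\theta)$ and $2^{-j}\partial_\theta h^j(\theta)$ are of the form $\langle h_*,As\rangle$ with $A[s]\le C$ and $\|s\|_1\le C2^{-j}$. Their norms in the Orlicz space of $e^{x^3}-1$ are thus at most $C2^{-j/3}$. Summation gives \eqref{tail}, since $\sum_j2^{-j/3}\min(1,2^j|\theta|)\le C|\theta|^{1/3}$. The upper bound in \eqref{rough} and, by Kolmogorov's criterion, H\"older continuity follow.

The lower bound rests on the estimate
\begin{equation}\label{ball}
 \PP\bigl(\|h_*-\bar h\|_1\le\varrho\bigr)\le Ce^{-c/\varrho^3}\quad\text{for every deterministic }\bar h\in L^1(\T)\, .
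\end{equation}
By approximation it suffices to prove it for $h_{n,0}$, with $\varrho$ small, $n$ large and $\bar h\in\cT_n$. Let $\mathcal B=\{h\in\cT_n:\|h-\bar h\|_1\le\varrho\}$ and
$$
 R(s)=\min_{h\in\mathcal B+s}\bigl(A[h]+W_0(h)\bigr)-W_0(\bar h+s)\, .
$$
By \eqref{incr}, $R(s)$ has Gaussian concentration with variance $\varrho$. By the shear, $\E R(s)-A[s]$ is the expectation of a minimum of affine functions of $s$, and so it is concave. Hence
\begin{equation}\label{half}
 \E R(s)\le\E R(0)+A[s]
\end{equation}
holds for at least one of any two opposite vectors $\pm s$.

For a large constant $K$ put $a=K\varrho$ and $k=\lfloor1/(Ka^3)\rfloor$. Consider the $2^{2k+1}$ elements of $\cT_k$ which take the values $\pm a$ at $2k+1$ equidistant nodes $\theta_i$. They satisfy $\|s\|_2\le Ca$ and $A[s]\le Cka^2$, and at least half of them satisfy \eqref{half}. From that half, a greedy choice selects a family $\mathcal S$ of at least $e^{ck}$ elements, any two of which differ at a quarter of the nodes or more. Their mutual distances in $L^1$ are at least $ca$, by Marcinkiewicz's inequality $\sum_i|s(\theta_i)|\le Ck\|s\|_1$ on $\cT_k$ \cite[Ch.~X, \S7]{Zy}. Sudakov's minoration and Gaussian concentration \cite{LT} show that, outside an event of probability $Ce^{-ck}$,
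$$
 \min_{s\in\mathcal S}W_0(\bar h+s)-W_0(\bar h)\le-c\sqrt{ak}\, ,\qquad\max_{s\in\mathcal S\cup\{0\}}|R(s)-\E R(s)|\le C\sqrt{\varrho k}\, .
$$
For some $s\in\mathcal S$, the least energy in $\mathcal B+s$ minus the least energy in $\mathcal B$ is then at most
$$
 -c\sqrt{ak}+C\sqrt{\varrho k}+Cka^2\le\sqrt{ak}\,\bigl(-c+CK^{-1/2}\bigr)<0\, .
$$
So $h_{n,0}\notin\mathcal B$, and \eqref{ball} is proved.

Let $S(\theta)=\E|h_*(\theta)-h_*(0)|^2$. For $r=2\pi/L$ with $L\in\mathbb N$, let $\varrho$ be the larger of $r$ and $\sup_{|\theta|\le r}S(\theta)^{1/2}$. Put $z_i=\lfloor h_*(ir)/\varrho\rfloor$, and let $\bar h=\varrho z_i$ on the arc $[ir,(i+1)r)$. By Markov's inequality, with probability at least $1/2$,
$$
 \|h_*-\bar h\|_1\le C\varrho\quad\text{and}\quad|z_0|+\sum_i|z_{i+1}-z_i|\le CL\, .
$$
At most $e^{CL}$ integer sequences obey the second bound. By \eqref{ball}, $1/2\le Ce^{CL-c/\varrho^3}$. It follows that $\sup_{|\theta|\le r}S(\theta)\ge cr^{2/3}$ for all small $r$.

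Finally, rotation invariance gives $S(\theta)=\sum_{j\ge1}S_j\sin^2(j\theta/2)$ with $S_j\ge0$. Averaging the upper bound in \eqref{rough} over $[0,r]$ shows that $\sum_{j>1/r}S_j\le Cr^{2/3}$. Splitting the sum at $j=1/r$ yields, for $K\ge1$ and small $r$,
$$
 c(Kr)^{2/3}\le\sup_{|\theta|\le Kr}S(\theta)\le CK^2S(r)+Cr^{2/3}\, .
$$
A large fixed $K$ gives the lower bound in \eqref{rough}. A nondegenerate Gaussian variable cannot have the tails \eqref{tail}, so $h_*$ is not Gaussian.
\end{proof}

\section{Fluctuation Analysis}
The reductions of Sections 4 and 5 can now be combined with the construction of $h_*$.

\begin{thm}\label{conv}
Let the substrate be as in Section 2, with $\sigma=\eps^\alpha$ and $1/3<\alpha<1/2$, and let $\gamma=(\sigma\eps)^{2/3}$. There are $c>0$ and, for each $\eps$, a coupling of the substrate with the curve $h_*$ of Theorem \ref{limit} such that the following holds with probability tending to one as $\eps\to0$. Ground states exist, and the wetted region $\Omega$ and shape function $\rho$ of each of them satisfy
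$$
 \bigl|\Omega\sym\{re_\theta:0\le r<1+\gamma h_*(\theta)\}\bigr|+\|\rho-\gamma h_*\|_1\le\eps^c\gamma\, .
$$
In particular, for any measurable choice of ground state, $\rho/\gamma\to h_*$ in law in $L^1(\T)$, and $|\Omega\sym B|/\gamma$ converges in law to the positive random variable $\|h_*\|_1$. The limits do not depend on $\alpha$, $q$ or $M$.
\end{thm}
\begin{proof}
Take $n$ from \eqref{meso}, $t=t_\eps$, and the coupling of Lemma \ref{couple}. Ground states exist because $\xi\prec\sigma$. Given one, let $f=m+g$ be the function of Theorem \ref{lin}, with $m=\Pi_nf$. Define
$$
 m^\circ=\gamma h_{n,t}\, ,\qquad g^\circ=-\tfrac12\cK\zeta_{m^\circ}\, .
$$
Proposition \ref{gauss}(c) and \eqref{scales} give $\|m^\circ\|^2\prec\gamma^2/t=\delta^2$. Lemma \ref{const} then gives $\|g^\circ\|\prec\delta$. So $m^\circ+g^\circ\in\cV$. By Lemmas \ref{taylor} and \ref{const} and Theorem \ref{lin}, the inequalities
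$$
 H(m)-e_\eps/4\le H(f)\le H(m^\circ+g^\circ)\le H(m^\circ)-e_\eps/4
$$
hold up to errors $O_\prec(\kappa\delta^2)$. Apply Lemma \ref{couple} to $m$ and $m^\circ$ and divide by $\gamma^2$. It follows that the value of $A[\cdot]+W_t$ at $m/\gamma$ exceeds its minimum over $\cT_n$ by
\begin{equation}\label{gap}
 O_\prec(\kappa/t)=O_\prec\bigl(\eps^{\alpha-1/3}\bigr)\, .
\end{equation}
Thus, with probability tending to one, $m/\gamma$ is an $\eta$-minimizer for $\eta=\eps^{(\alpha-1/3)/2}$. Proposition \ref{gauss}(a) and (c), Theorem \ref{limit}, and Markov's inequality give
$$
 \|m/\gamma-h_*\|_1\prec\eta^{1/2}+t^{1/4}+n^{-1/13}\, .
$$
By Theorem \ref{lin} and \eqref{basic}, moreover,
$$
 |\Omega\sym\Omega_m|\le|\Omega\sym\Omega_f|+\|g\|_1\prec\frac{\delta^2}\kappa+\frac\delta{\sqrt n}\le C\kappa^2t\,\gamma\, .
$$
All of $\eta$, $t$, $1/n$ and $\kappa$ are bounded by positive powers of $\eps$. It remains to observe that $\|\rho-m\|_1\le|\Omega\sym\Omega_m|$, and that $\Omega_{\gamma h_*}$ differs from $\{r<1+\gamma h_*\}$ by an area $O_\prec(\gamma^2)$. Positivity of $\|h_*\|_1$ is a consequence of \eqref{ball}.
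\end{proof}

\begin{rem}
The two restrictions on $\alpha$ are of a different nature. The condition $\alpha<1/2$ means that $\gamma\gg\eps$, so that the contact line wanders across many layers of defects. This is what removes the profile $q$ from the limit. The condition $\alpha>1/3$ belongs to the method. The errors of Sections 4 and 5 are bounded in absolute value, and \eqref{gap} requires them to be smaller than $\gamma^2$. It is natural to expect the same limit for stronger disorder, including fixed $\sigma$, but this is not proved here. It would call for a version of Lemma \ref{key} in which the energy is not quadratic and the noise is not Gaussian. Nor does the theorem describe the metastable equilibria in which \eqref{deq} may become trapped.
\end{rem}

\end{document}
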